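\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Hecke operators and degenerate Lax matrices]{Hecke operators and degenerate Lax matrices: The compactness conjecture on the projective line beyond type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

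\begin{abstract}
We prove the compactness conjecture of Etingof, Frenkel and Kazhdan for the projective line with at least three parabolic points, over any local field of characteristic zero, for the split adjoint groups of types $B_r$, $C_r$, $D_{2k}$, $E_7$, $E_8$, $F_4$ and $G_2$. For every non-zero dominant coweight the Hecke operators are shown to be compact and self-adjoint, to commute, and to have no common kernel. Their joint spectrum is therefore discrete with finite multiplicities. A Hecke operator resembles a Q-operator, being obtained in the spinor case by integrating a degenerate Lax matrix over its oscillator variables. A rigid level structure bounds its norm by a scalar integral. After factorising into elementary Lax matrices, the convergence of this integral follows from an estimate for binary quadratic forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

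Hecke operators for curves over a local field were considered by Braverman and Kazhdan \cite{BK06} and by Kontsevich \cite{Kon}. Over the complex numbers they are tied to the spectral problem of the quantum Hitchin system, formulated by Teschner \cite{Tes} and by Etingof, Frenkel and Kazhdan \cite{EFK1}. The latter authors then defined Hecke operators on half-densities on the moduli space of $G$-bundles. They conjectured that these extend to commuting compact normal operators without common kernel \cite[Conjecture 1.2]{EFK2}. This compactness conjecture is what provides the analytic Langlands correspondence with a discrete spectrum. They proved it for $G=PGL_2$ on the projective line with parabolic points \cite{EFK3}, see also the survey \cite{BK21}. We are not aware of a proof, even of boundedness, for a split simple group outside type $A$.

Here we prove the conjecture on the projective line for every split simple adjoint group whose Weyl group contains $-1$. These are the types
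\begin{equation}\label{eq:types}
 A_1,\quad B_r,\quad C_r,\quad D_{2k},\quad E_7,\quad E_8,\quad F_4,\quad G_2 .
\end{equation}
The coweight is arbitrary and need not be minuscule. The precise statement is at the end of Section~\ref{sec:hecke}.

Hecke operators have a parallel in Frassek's construction of Q-operators for orthogonal spin chains \cite{Fra}, which extends the approach of \cite{BLMS}. There one writes a degenerate Lax matrix in factorised form, takes a regularised trace over its oscillators, and relates the resulting objects by refactorising products of Lax matrices. Costello, Gaiotto and Yagi identified these matrices with 't~Hooft lines \cite{CGY}, so their classical versions describe Hecke modifications. The Hecke operator of spinor type has a similar form, with the trace replaced by an integral. In general, convergence is proved one elementary factor at a time, and compactness comes from taking a high power.

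Several ideas are borrowed. The isomorphism that defines the operators is due to Beilinson and Drinfeld \cite{BD}. The outline of the argument comes from the case of $PGL_2$ in \cite{EFK3}: write the operator as an integral of unitary operators, pass to a high power, and let the Hecke point approach a parabolic point. The rigid level structure is the one used by Yun to construct exceptional motives \cite{Yun}. Passing to fibrewise norms is Herz's majorisation principle \cite{Herz}, and the reduction to rank one is modelled on that of Gindikin and Karpelevich \cite{GK}. The main new step is to compare with a rigid moduli problem and to show that its theta divisor has log canonical threshold greater than $1/2$.

Section~\ref{sec:hecke} defines the operators, and Section~\ref{sec:lax} writes them in terms of Lax matrices for $D_r$. The rigid level structure is introduced in Section~\ref{sec:rigid}. Section~\ref{sec:fact} contains the estimates, and Section~\ref{sec:proof} derives the conjecture from them. Two elementary facts are collected in Appendix~\ref{app}.

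\section{Hecke operators}\label{sec:hecke}

Let $F$ be a local field of characteristic zero and $|\cdot|$ its module. For $F=\C$ this is the square of the usual modulus. Let $G$ be a split simple adjoint group of one of the types \eqref{eq:types}, so that the longest Weyl group element is $w_0=-1$. Let $X=\PP^1$ have coordinate $z$, and let $S\subset X(F)$ consist of $m\geq3$ points. We may assume that $0,1,\infty\in S$.

A level structure is a choice of a connected parahoric subgroup of the loop group at each point of $S$. Bundles with this level structure, i.e.\ torsors under the corresponding Bruhat--Tits group scheme, form a smooth algebraic stack \cite{Hei}. Its tangent complex at $E$ is $R\Gamma(X,\ad E)[1]$, and its canonical line is
\begin{equation}
 K_E=\det R\Gamma(X,\ad E).
\end{equation}
Conjugating one of the parahoric subgroups gives an isomorphic stack. If all of them are Iwahori subgroups we obtain the stack $\cB$ of $G$-bundles with Borel reductions at $S$. Three generic flags have trivial stabiliser, so $\cB$ contains a dense open variety. We denote by $\cH$ the Hilbert space of square integrable half-densities on its $F$-points. This space does not depend on the choice of the open variety.

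Let $x\in X(F)\setminus S$ and let $\lambda$ be a dominant coweight. The modifications of $E$ of type $\lambda$ at $x$ form a smooth variety $\Gr^\lambda_E$. We write $E_s$ for the bundle given by $s\in\Gr^\lambda_E$. Let $\Lambda$ and $\Lambda_s$ be the lattices of sections of $\ad E$ and $\ad E_s$ on the formal disc at $x$. Both equal their own orthogonal complement for the residue of the Killing form. Hence the tangent space $\Lambda/(\Lambda\cap\Lambda_s)$ of $\Gr^\lambda_E$ is dual to $\Lambda_s/(\Lambda\cap\Lambda_s)$, and
\begin{equation}\label{eq:BD}
 \cL_s:=K_{E_s}\otimes K_E^{-1}
 =\det\frac{\Lambda_s}{\Lambda\cap\Lambda_s}\otimes\Bigl(\det\frac{\Lambda}{\Lambda\cap\Lambda_s}\Bigr)^{-1}
 \cong K_{\Gr^\lambda_E,\,s}^{\otimes2}.
\end{equation}
Up to a constant this is the square of the isomorphism of \cite{BD} used in \cite{EFK2}. It is local at $x$, and therefore the same for all level structures.

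By \eqref{eq:BD}, a half-density $\psi$ on $\cB$ restricts to a density on $\Gr_E^\lambda(F)$ with values in $|K_E|^{1/2}$. The Hecke operator is
\begin{equation}\label{eq:H}
 \bigl(H_\lambda(x)\psi\bigr)(E)=\int_{s\in\Gr^\lambda_E(F)}\psi(E_s).
\end{equation}
For non-negative measurable $\psi$ this is defined with values in $[0,\infty]$. On such half-densities Tonelli's theorem gives
\begin{equation}\label{eq:formal}
\begin{gathered}
 \langle H_\lambda(x)\psi,\varphi\rangle=\langle\psi,H_\lambda(x)\varphi\rangle,\qquad
 H_\lambda(x)H_\mu(x)=c_{\lambda\mu}H_{\lambda+\mu}(x),\\
 H_\lambda(x)H_\mu(x')=H_\mu(x')H_\lambda(x)\quad (x\neq x'),
\end{gathered}
\end{equation}
with constants $c_{\lambda\mu}>0$, cf.~\cite{EFK2}.

For the first relation, note that \eqref{eq:BD} makes $\varphi(E)\psi(E_s)$ a density on the space of pairs $(E,E_s)$. This construction is symmetric in the two bundles, and the inverse modification has type $-w_0\lambda=\lambda$. For the second, the space of successive modifications of types $\lambda$ and $\mu$ maps birationally to $\Gr^{\lambda+\mu}_E$. The two resulting isomorphisms \eqref{eq:BD} are equivariant for a transitive action of $G[[z-x]]$, hence proportional. Evaluating in a basis of root vectors shows that $c_{\lambda\mu}=c_{\mu\lambda}$. The third relation holds because modifications at different points are independent.

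We prove the following for every dominant coweight $\lambda\neq0$.
\begin{itemize}
\item[\bf(A)] The integral \eqref{eq:H} defines a bounded self-adjoint operator on $\cH$. All these operators commute.
\item[\bf(B)] The operator $H_\lambda(x)$ is compact.
\item[\bf(C)] The intersection of the kernels of $H_\lambda(x)$ over all $x\in X(F)\setminus S$ is zero.
\end{itemize}
This is the compactness conjecture for $(G,X,S)$. By the spectral theorem it implies that $\cH$ is an orthogonal sum of finite-dimensional joint eigenspaces.

\section{Lax matrices for $D_r$}\label{sec:lax}

We first look at an example, which explains the difficulty. The spinor Lax matrix of \cite{Fra} is
\begin{equation}\label{eq:lax}
 \mathbf L(z)=\begin{pmatrix}\mathrm I&\bar{\mathbf A}\\0&\mathrm I\end{pmatrix}
 \begin{pmatrix}z\,\mathrm I&0\\0&\mathrm I\end{pmatrix}
 \begin{pmatrix}\mathrm I&0\\ \mathbf A&\mathrm I\end{pmatrix},
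\end{equation}
where the $r\times r$ blocks $\mathbf A$ and $\bar{\mathbf A}$ are antisymmetric about the antidiagonal. Replace the oscillators by commuting variables. Then $\mathbf L(z-x)$ is an orthogonal similitude with multiplier $z-x$, and defines a loop in the adjoint group. It describes a modification of the trivial bundle at $x$ of spinor type. The entries of $\mathbf A$ are coordinates on the big cell of $\Gr^\lambda_E$, and the first factor is a change of frame.

Fix the flag at $\infty$ to be a Borel subgroup $B$ containing the last factor of \eqref{eq:lax}. For a suitable constant matrix $\dot w$, the loop $g_{\mathbf A}(z)=\dot w\,\mathbf L(z-x)|_{\bar{\mathbf A}=0}$ normalises the Iwahori subgroup at $\infty$. Using this to identify the components of $\cB$, and writing $y_i\in G/B$ for the flags at the finite points $t_i\in S$, we get
\begin{equation}\label{eq:Q}
 (H_\lambda(x)\psi)(y)=c\int\psi\bigl(g_{\mathbf A}(t_1)y_1,\dots,g_{\mathbf A}(t_{m-1})y_{m-1}\bigr)
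 \prod_{i}\bigl|\operatorname{Jac}_{y_i}g_{\mathbf A}(t_i)\bigr|^{1/2}\,d\mathbf A .
\end{equation}
So the Hecke operator is a product of Lax matrices over the sites, integrated over the oscillator variables. In \cite{Fra} the product of two degenerate spinor Lax matrices is refactorised into a non-degenerate one. The counterpart here is the relation between $H_\lambda(x)^2$ and $H_{2\lambda}(x)$ in \eqref{eq:formal}.

Each factor in \eqref{eq:Q} acts unitarily on $L^2(G/B)$. However, the measure $d\mathbf A$ is infinite, and $\psi$ is only square integrable modulo $B$. For $PGL_2$ both problems disappear once three of the flags are used to fix the frame. In higher rank three flags have moduli. We shall instead fix the frame by a coarser structure at three points.

\section{A rigid level structure}\label{sec:rigid}

\subsection{Definition}
Let $\hgt\alpha$ be the height of a root $\alpha$, and give the Cartan subalgebra $\g_0$ height zero. Let $P_0$ and $P_\infty$ be the parahoric subgroups at $0$ and $\infty$ whose Lie algebras are spanned by the spaces $\g_\alpha z^k$ with
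\begin{equation}
 2k+\hgt\alpha\geq0\qquad\text{and}\qquad 2k+\hgt\alpha\leq0,
\end{equation}
respectively. Both have as reductive quotient the split group $G_0$ whose roots are those of even height. Following \cite{Yun}, let $\cS$ be the stack of bundles with level $P_0$ at $0$, level $P_\infty$ at $\infty$, an Iwahori subgroup $I$ at $1$, and no further structure. It is defined over $\mathbb Q$.

We choose the Iwahori subgroups that define $\cB$ inside $P_0$ and $P_\infty$. This gives a fibration $\pi:\cB\to\cS$ whose fibre $Y_E$ is a form of the flag variety $Y$ of
\begin{equation}
 \GG=G_0\times G_0\times G^{m-3}.
\end{equation}
It is associated with the $\GG$-torsor given by the fibres of $E$ at $S\setminus\{1\}$. A modification away from these points does not change this torsor.

In the rest of this section we work over $\C$.

\subsection{The open point}
Put $\theta=\Ad\rho^\vee(-1)$. This involution comes from $\operatorname{diag}(-1,1)$ in the principal $PGL_2$. That element is conjugate to the Weyl element of $PGL_2$, whose image inverts $\rho^\vee$ and so represents $w_0=-1$. Hence there is a Cartan subalgebra $\h$ on which $\theta=-1$. Choose a Borel subalgebra $\bo\supset\h$. Then $\theta$ exchanges opposite root spaces of $\h$, so that
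\begin{equation}\label{eq:split}
 \g^\theta\cap\bo=0,\qquad\dim\g^\theta=\dim\g/\bo .
\end{equation}

Let $E_0\in\cS$ be the trivial torsor with flag $\bo$ at $z=1$. Put $z=w^2$ and conjugate by $\rho^\vee(w)$, which sends $\g_\alpha z^k$ to $\g_\alpha w^{2k+\hgt\alpha}$. Sections of $\ad E_0$ become $\g$-valued functions $\xi(w)$, regular at $0$ and $\infty$, with
\begin{equation}\label{eq:sections}
 \xi(-w)=\theta\xi(w),\qquad\xi(1)\in\bo .
\end{equation}
Without the condition at $1$ this sheaf is a sum of copies of $\mathcal O$ and $\mathcal O(-1)$, with space of global sections $\g^\theta$. Therefore \eqref{eq:split} gives
\begin{equation}\label{eq:rigid}
 H^0(X,\ad E_0)=H^1(X,\ad E_0)=0 .
\end{equation}
Thus $E_0$ is an open point of $\cS$ with finite automorphism group.

\subsection{Elementary Lax matrices}
For each node $j$ of the affine Dynkin diagram let $\phi_j$ be the corresponding homomorphism from $SL_2$ to the loop group at $z=1$, and put
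\begin{equation}\label{eq:elem}
 \ell_j(a)=\phi_j\begin{pmatrix}a&-1\\1&0\end{pmatrix}.
\end{equation}
These are the analogues of \eqref{eq:lax} with a single variable. By the Bruhat decomposition every point of the affine flag variety has a factorised form
\begin{equation}\label{eq:bruhat}
 \tau\,\ell_{j_1}(a_1)\cdots\ell_{j_n}(a_n)\,I ,
\end{equation}
where the word is reduced and $\tau$ runs over the finitely many elements of length zero. Each $\tau$ normalises $I$. It thus defines an automorphism of $\cS$ that preserves the sheaves $\ad E$ and permutes the nodes.

Let $\pi_j:\cS\to\cS_j$ be the $\PP^1$-fibration obtained by enlarging $I$ to the $j$th minimal parahoric subgroup. We call its fibres $j$-lines. Modifying a bundle by $\ell_j(a)$ moves it along a $j$-line. By Appendix~\ref{app}, every point of $\cS$ is a modification of $E_0$ at $z=1$. So \eqref{eq:bruhat} shows that
\begin{equation}\label{eq:chain}
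 \text{every point of $\cS$ is joined to one of the points $\tau E_0$ by a chain of lines.}
\end{equation}

\subsection{The theta function}\label{sec:theta}
By \eqref{eq:rigid} and \eqref{eq:chain}, the Euler characteristic of $\ad E$ vanishes on all of $\cS$. Locally $R\Gamma(X,\ad E)$ is then a map between vector bundles of equal rank. Its determinant is a section
\begin{equation}
 \Delta\in H^0(\cS,K^{-1}),
\end{equation}
defined over $\mathbb Q$, which vanishes exactly where $H^0(X,\ad E)\neq0$. Every point of $\cS^\circ=\{\Delta\neq0\}$ is open. Hence $\cS^\circ$ is dense and consists of the points $\tau E_0$, one in each component.

The bundle $K^{-1}$ has degree two on a $j$-line, since it restricts to the tangent bundle. Thus $\Delta$ restricts to a binary quadratic form. We claim that
\begin{equation}\label{eq:two}
 \text{on every line through a point of $\cS^\circ$, the form $\Delta$ has two distinct zeros.}
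\end{equation}

It suffices to check this at $E_0$. The sheaf $\ad\pi_j(E_0)$ contains $\ad E_0$ with colength one. By \eqref{eq:rigid} its sections form a line $\C\xi_j$. The points of the $j$-line are the Borel subalgebras of the $j$th copy of $\mathfrak{sl}_2$, and $\Delta$ vanishes at those which contain the image of $\xi_j$.

To find $\xi_j$, let $e_j$ be the simple root vectors of $(\bo,\h)$ and let $f$ be a lowest root vector. Put $u=(w-1)/(w+1)$. This is a local coordinate at $w=1$ with $u(-w)=1/u(w)$. Then
\begin{equation}
 \xi_j=e_j+\theta e_j\quad(j\neq0),\qquad\xi_0=u\,f+u^{-1}\theta f
\end{equation}
are regular at $0$ and $\infty$, satisfy the first condition in \eqref{eq:sections}, and lie in the $j$th minimal parahoric subalgebra at $w=1$. In each case the image in $\mathfrak{sl}_2$ is a sum of two non-zero opposite root vectors. It is therefore regular semisimple and lies in exactly two Borel subalgebras. This proves \eqref{eq:two}.

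\section{Factorisation and convergence}\label{sec:fact}

In what follows $\|\cdot\|$ is the norm given by a continuous metric on the relevant line bundle. On compact sets the choice of metric only affects constants.

\subsection{Integrating one factor at a time}\label{sec:lct}
We show that for every smooth morphism $V\to\cS$ from an $F$-variety and every $v\in V(F)$,
\begin{equation}\label{eq:lct}
 \|\Delta\|^{-b}\ \text{ is integrable near $v$ for some }b>\tfrac12 .
\end{equation}
By a log resolution, it suffices to show that the log canonical threshold of $\Delta$ exceeds $1/2$ at every geometric point. This threshold is invariant under smooth pull-back and field extension, and over $\C$ it is the supremum of the exponents of local integrability \cite{Kol}. So we may take $F=\C$, and we only need one smooth chart through each point of $\cS$.

The charts are provided by the factorisation \eqref{eq:bruhat}. Given a word $j_1,\dots,j_n$, let $V_0$ be a point mapping to some $\tau E_0$, and put
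\begin{equation}
 V_k=V_{k-1}\times_{\cS_{j_k}}\cS,\qquad f_k:V_k\to\cS\ \text{ the second projection}.
\end{equation}
Thus $V_k$ is a $\PP^1$-bundle over $V_{k-1}$, with a section on which $f_k=f_{k-1}$. In particular $V_k$ is smooth and projective. The map $f_0$ is \'etale by \eqref{eq:rigid}. Each $f_k$ is a base change of $\pi_{j_k}\circ f_{k-1}$, hence smooth by induction. By \eqref{eq:chain} these charts cover $\cS$.

Put $\delta_k=f_k^*\Delta$. We show by induction on $k$ that $\|\delta_k\|^{-b}$ is integrable on $V_k$ for some $b>1/2$. This is clear for $k=0$. Over $v\in V_{k-1}$ the section $\delta_k$ is a binary quadratic form $q_v$, and
\begin{equation}\label{eq:lower}
 \|q_v\|\geq c\,\|\delta_{k-1}(v)\|,\qquad\|\disc q_v\|\geq c\,\|\delta_{k-1}(v)\|^N
\end{equation}
for some $c>0$ and $N\geq2$. The first inequality follows by evaluating $q_v$ on the section. For the second, \eqref{eq:two} says that the discriminant can vanish only where $\delta_{k-1}$ does. By the Nullstellensatz it locally divides a power of $\delta_{k-1}$, and $V_{k-1}$ is compact.

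For $1/2<b<1$ we have, by Appendix~\ref{app},
\begin{equation}\label{eq:quad}
 \int_{\PP^1(\C)}\|q(a)\|^{-b}\,da\leq C_b\,\|q\|^{b-1}\,|\disc q|^{\frac12-b},
\end{equation}
where $da$ is the rotation invariant measure. Both exponents on the right are negative. Inserting \eqref{eq:lower}, the integral of $\|\delta_k\|^{-b}$ over the fibre at $v$ is at most
\begin{equation}
 C\,\|\delta_{k-1}(v)\|^{-b'},\qquad b'=\tfrac12+(N-1)\bigl(b-\tfrac12\bigr).
\end{equation}
Since $b'\to1/2$ as $b\to1/2$, this is integrable on $V_{k-1}$ for $b$ close enough to $1/2$. The induction is complete and \eqref{eq:lct} follows.

\subsection{The measure on Hecke modifications}\label{sec:measure}
We return to $F$. Fix $E\in\cS^\circ(F)$ with $Y_E(F)\neq\emptyset$, and fix $\lambda$. For later use we allow $x$ to approach $1$, and put $X'=(X\setminus S)\cup\{1\}$.

Let $\cX\to X'$ be the closure of the family $\Gr^\lambda_E$ in the space of all modifications of $E$ at a moving point. This is the global Schubert variety of \cite{Gai,Zhu}. It is proper over $X'$. Its fibre over $x\neq1$ is $\overline{\Gr}{}^\lambda_E$, and its fibre over $1$ lies in the affine flag variety. It carries an action of the smooth group scheme $\cJ\to X'$ of jets at $x$, of a fixed high order, of automorphisms of $E$. The line bundle $\cL$ of \eqref{eq:BD} is defined on all of $\cX$. It is $\cJ$-equivariant, being a relative determinant of lattices. We fix a metric on it.

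For $x\neq1$, the isomorphism \eqref{eq:BD} turns the unit section of $|\cL|^{1/2}$ into a measure $\sigma_x$ on $\Gr^\lambda_E(F)$. Its total mass $|\sigma_x|$ is finite, as noted in \cite{EFK2}. Indeed, $\overline{\Gr}{}^\lambda_E$ is normal and Gorenstein with rational singularities \cite{Fal,Zhu}, and its boundary has codimension at least two. So \eqref{eq:BD} extends to a regular map from $\cL$ to the square of the canonical bundle of a resolution. On that resolution $\sigma_x$ is a continuous density.

Let $\delta(s)=\Delta(E_s)/\Delta(E)$, which is a section of $\cL^{-1}$. We claim that for every compact set $D\subset X'(F)$ there are $b>1/2$ and $C$ such that
\begin{equation}\label{eq:main}
 \int\|\delta\|^{-b}\,d\sigma_x\leq C\,|\sigma_x|\qquad\text{for all }x\in D\setminus\{1\}.
\end{equation}

To see this, consider the morphism
\begin{equation}\label{eq:orbit}
 \cJ\times_{X'}\cX\to\cS\times\cX,\qquad(g,s)\mapsto(E_{gs},s).
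\end{equation}
Both sides are smooth over $\cX$. The differential along a fibre, at a point with $gs=s'$, has the same image as the connecting map
\[
 (\Lambda+\Lambda_{s'})/\Lambda_{s'}\longrightarrow H^1(X,\ad E_{s'}).
\]
The cokernel of this map is $H^1(X,\ad E+\ad E_{s'})$. It is a quotient of $H^1(X,\ad E)=0$. Hence \eqref{eq:orbit} is smooth. The argument includes the fibre $x=1$.

Every $F$-point of $\cS$ lifts to some smooth chart $V$ \cite[Chapter 6]{LMB}. After pulling back to $V$, the implicit function theorem makes \eqref{eq:orbit} locally a projection, continuously in the parameter $s$. Let $U$ be a compact neighbourhood of the unit section of $\cJ(F)$ over $D$. Equip its fibres $U_x$ with Haar measures that vary continuously. Then \eqref{eq:lct} and compactness give $b>1/2$ and $C'$ with
\begin{equation}\label{eq:average}
 \int_{U_x}\|\delta(gs)\|^{-b}\,dg\leq C'\qquad\text{for all }x\in D,\ s\in\cX_x(F).
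\end{equation}

The isomorphism \eqref{eq:BD} is equivariant. So an element of $U_x$ changes $\sigma_x$ only by the factor by which it changes the metric, and this factor is uniformly bounded above and below. Consequently
\[
 \int\|\delta(s)\|^{-b}\,d\sigma_x(s)\leq C''\int\|\delta(gs)\|^{-b}\,d\sigma_x(s)\qquad(g\in U_x).
\]
Averaging over $U_x$ and using \eqref{eq:average} proves \eqref{eq:main}. In particular the measure
\begin{equation}\label{eq:nu}
 \nu_{E,x}=\|\delta\|^{-1/2}\,\sigma_x ,
\end{equation}
which does not depend on the metric, has finite mass.

\section{Hecke operators as integrals of unitary operators}\label{sec:proof}

\subsection{Boundedness}
The stack $\cS^\circ$ has finitely many geometric points, each with a finite automorphism group. The first Galois cohomology of a finite group over $F$ is finite. So $\cS^\circ(F)$ has finitely many isomorphism classes. We keep only those $E$ with $Y_E(F)\neq\emptyset$. For these the $\GG$-torsor reduces to a split Borel subgroup. It is therefore trivial, and we fix a trivialisation.

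We have $K_{\cB}=\pi^*K_{\cS}\otimes K_Y$. A half-density on the dense open substack $\pi^{-1}(\cS^\circ)$ can thus be written as $|\Delta(E)|^{-1/2}\psi_E$, where $\psi_E$ is a half-density on $Y_E(F)$. As $Y_E\to\cB$ is \'etale,
\begin{equation}\label{eq:dec}
 \cH=\bigoplus_E L^2\bigl(Y_E(F)\bigr)^{\Aut_F(E)},\qquad
 \|\psi\|^2=\sum_E\frac{\|\psi_E\|^2}{|\Aut_F(E)|}.
\end{equation}

A modification at $x$ identifies $Y_{E_s}$ with $Y_E$, and $E_s\in\cS^\circ(F)$ for almost every $s$. In this notation \eqref{eq:H} reads
\begin{equation}\label{eq:Hrigid}
 \bigl(H_\lambda(x)\psi\bigr)_E=\int\psi_{E_s}\,d\nu_{E,x}(s).
\end{equation}
The $L^2$-norm of $\psi_{E_s}$ depends only on the isomorphism class of $E_s$. Minkowski's inequality therefore gives
\begin{equation}
 \bigl\|(H_\lambda(x)\psi)_E\bigr\|\leq|\nu_{E,x}|\,\max_{E'}\|\psi_{E'}\| .
\end{equation}
The right-hand side is finite by \eqref{eq:nu}. So $H_\lambda(x)$ is bounded, and the integral converges absolutely almost everywhere for every $\psi\in\cH$. Together with \eqref{eq:formal} this proves (A). Note that the bound does not depend on the number of parabolic points.

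\subsection{Compactness}
A self-adjoint operator is compact if one of its powers is. By \eqref{eq:formal} it suffices to treat $H_\mu(x)$ with $\mu=2n\lambda$ for one large $n$. This $\mu$ lies in the coroot lattice, because $2\lambda=\lambda-w_0\lambda$. Hence $H_\mu(x)$ preserves the components.

Fix $E,E'\in\cS^\circ(F)$ in the same component. Let $W_\mu$ be the variety of pairs consisting of $s\in\Gr^\mu_E$ and an isomorphism $E_s\cong E'$. It is a torsor under the finite group $\Aut(E')$ over a dense open subset of $\Gr_E^\mu$. Comparing the two trivialised $\GG$-torsors gives a morphism
\begin{equation}
 \gamma:W_\mu\to\GG .
\end{equation}
In the language of Section~\ref{sec:lax}, $\gamma$ is the list of values of the Lax matrix at the parabolic points. Let $\varrho$ be the unitary representation of $\GG(F)$ on half-densities on $Y(F)$. By \eqref{eq:Hrigid}, the block of $H_\mu(x)$ from $E'$ to $E$ is the restriction to invariants of
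\begin{equation}\label{eq:block}
 \frac1{|\Aut_F(E')|}\int_{W_\mu(F)}\varrho\bigl(\gamma(s)\bigr)\,d\nu_{E,x}(s).
\end{equation}

We claim that, for large $n$, the map $\gamma$ is dominant on every component of $W_\mu$. This can be checked over $\C$, where $E\cong E'$. By Appendix~\ref{app}, every element of $\GG(\C)$ is induced by an automorphism of $E$ over $X\setminus\{x\}$ that comes from the simply connected cover. Such an automorphism defines a modification $E_s\cong E$ with $s$ in the neutral component of the affine Grassmannian.

Since $G$ is simple and $\lambda\neq0$, this component is the increasing union of the varieties $\overline{\Gr}{}^{2n\lambda}_E$. The group $\GG(\C)$ is not a countable union of proper subvarieties. So the extension of $\gamma$ over $\overline{\Gr}{}^{2n\lambda}_E$ is dominant for all large $n$, and by density so is $\gamma$ itself. Finally $\Aut(E')$ permutes the components of $W_\mu$ transitively and acts on $\GG$ by translations. This proves the claim.

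In characteristic zero a dominant map is smooth outside a proper subvariety. The push-forward of the finite measure in \eqref{eq:block} is therefore absolutely continuous. Hence the block equals $\varrho(h)$ for some $h\in L^1(\GG(F))$. If $h$ is continuous with compact support, then $\varrho(h)$ has a continuous kernel on the compact space $Y(F)\times Y(F)$, so it is compact. The general case follows from $\|\varrho(h)\|\leq\|h\|_1$. As there are finitely many blocks, (B) is proved.

\subsection{The common kernel}
The operators $H_\lambda(x)$ and $H_{2\lambda}(x)$ have the same kernel, so we may assume that $\lambda$ lies in the coroot lattice. The fibre $\cX_1$ is then contained in the neutral component of the affine flag variety. Let $s_0\in\cX_1$ be the trivial modification.

Choose a sequence $x_n\to1$ with $x_n\neq1$. Since $\cX$ is proper, we may assume that $\sigma_{x_n}/|\sigma_{x_n}|$ converges weakly to a probability measure $\sigma$ on $\cX_1(F)$. We show that $\sigma$ is concentrated at $s_0$.

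The functional $\varphi\mapsto\int\|\varphi\|\,d\sigma_x$ on non-negative continuous sections of $|\cL|^{1/2}$ is invariant under $\cJ_x(F)$. Every element of $\cJ_1(F)$ extends to a continuous local section, because $\cJ$ is smooth. So the functional defined by $\sigma$ is invariant under the Iwahori subgroup.

Consider a Bruhat cell of positive length $k$, with the coordinates $a_1,\dots,a_k$ of \eqref{eq:bruhat}. A unipotent subgroup of $I$ acts simply transitively on it, with Haar measure $da_1\cdots da_k$. Let $e$ be a trivialisation of $\cL$ on the cell that is invariant under this subgroup. By uniqueness of Haar measure, the restriction of $\sigma$ to the cell is
\begin{equation}\label{eq:cell}
 c\,\|e\|^{-1/2}\,da_1\cdots da_k,\qquad c\geq0 .
\end{equation}
For fixed $a_1,\dots,a_{k-1}$ the last variable runs along a line, on which $\cL$ has degree $-2$. The section $e$ has neither zeros nor poles for finite $a_k$, so $\|e\|$ grows like $|a_k|^2$. The integral of \eqref{eq:cell} over $a_k$ therefore diverges unless $c=0$. As $\sigma$ is finite, it gives no mass to any cell of positive length. The only remaining point is $s_0$.

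Now fix $\psi\in\cH$. The function $s\mapsto\psi_{E_s}\in L^2(Y_E(F))$ is bounded where it is defined. It is continuous at $s_0$, because $\cS^\circ$ is \'etale and $\varrho$ is strongly continuous. The function $\|\delta\|$ is continuous and non-zero at $s_0$. For a neighbourhood $\Omega$ of $s_0$ in $\cX(F)$, H\"older's inequality and \eqref{eq:main} give
\[
 \frac{\nu_{E,x_n}(\Omega^c)}{|\sigma_{x_n}|}\leq C^{\frac1{2b}}
 \left(\frac{\sigma_{x_n}(\Omega^c)}{|\sigma_{x_n}|}\right)^{1-\frac1{2b}}\longrightarrow0 .
\]
Here the strict inequality $b>1/2$ is used. From \eqref{eq:Hrigid} we conclude that
\begin{equation}
 \lim_{n\to\infty}\frac{\bigl(H_\lambda(x_n)\psi\bigr)_E}{|\sigma_{x_n}|}=\|\delta(s_0)\|^{-1/2}\,\psi_E
\end{equation}
in $L^2(Y_E(F))$. If $\psi$ is annihilated by all $H_\lambda(x)$, then $\psi_E=0$ for every $E$. This proves (C).

\section{Conclusion}
We have proved all parts of the compactness conjecture on the projective line for the groups \eqref{eq:types}. The argument is uniform in the group, the coweight and the local field. Apart from standard facts about bundles and Schubert varieties, it rests on two properties of the level structure: the vanishing \eqref{eq:rigid}, and the simplicity of the zeros \eqref{eq:two} along each elementary Lax matrix.

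The types $A_r$ with $r\geq2$, $D_r$ with $r$ odd, and $E_6$ are not covered. For these $\dim\g^\theta>\dim\g/\bo$, so the generic point of $\cS$ has an automorphism group of positive dimension and \eqref{eq:rigid} fails. A different rigid level structure with property \eqref{eq:two} would serve equally well. We also make no claim for fields of positive characteristic, or for curves of higher genus, where no rigid comparison problem is available. Over $\C$, a natural next step is to identify the discrete spectrum found here with the real opers predicted in \cite{EFK1,EFK2}.

\appendix
\section{Quadratic forms and strong approximation}\label{app}

We first prove \eqref{eq:quad}. Both sides are homogeneous of degree $-b$ in $q$, so let $\|q\|=1$. Up to a bounded factor, $q$ is a product of two linear forms of norm one. If its roots stay a fixed distance apart, the integral is bounded because $b<1$. Otherwise rotate the roots to $0$ and $d$ with $d$ small. Then $|\disc q|$ is comparable to $|d|^2$, and the integral is at most a constant times
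\[
 1+\int_{\C}|a|^{-b}|a-d|^{-b}\,d^2a=1+C\,|d|^{1-2b}.
\]
The last integral converges for $1/2<b<1$, and its dependence on $d$ follows by rescaling. This gives \eqref{eq:quad}.

Next let $p\in X(\C)$, and let $\widetilde G$ be the simply connected cover of $G$. The group $\widetilde G(\C(z))$ is dense in the adelic group of $\widetilde G$ over the affine line $X\setminus\{p\}$. Indeed, that group is topologically generated by its root subgroups, and for these the statement is the Chinese remainder theorem. We have used two consequences, cf.~\cite{Hei}.

First, every point of $\cS(\C)$ is trivial over $X\setminus\{1\}$. A torsor is generically trivial by Steinberg's theorem, and hence given by an adelic double coset. Rational points of the maximal torus move this coset into the image of $\widetilde G$, since the affine line has trivial Picard group. Density then shows that the coset is trivial.

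Second, each parahoric subgroup of $\widetilde G$ maps onto the complex points of the reductive quotient of the corresponding parahoric subgroup of $G$. Taking $p=x$, density shows that the automorphisms of a torsor over $X\setminus\{x\}$ which come from $\widetilde G$ induce every element of $\GG(\C)$.

\end{document}
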